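\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\prm}{\partial}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cqed}{\renewcommand{\qedsymbol}{$\lrcorner$}}

\title{Near-Quadratic Sparsification for Steiner Problems on Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an unweighted plane graph whose outer face is bounded by a cycle of length $k$.
Pilipczuk, Pilipczuk, Sankowski, and van Leeuwen showed how to find $\Oh(k^{142})$ edges that contain an
optimal Steiner tree for every set of terminals on this cycle, and conjectured that $\Oh(k^2)$ edges suffice.
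We give a polynomial-time algorithm that finds such a set of $k^2\log^{\Oh(1)}k$ edges.
The square grid needs $\Omega(k^2)$ edges, so this determines the exponent and proves the conjecture
up to a polylogarithmic factor.

For instances whose optimal solution has $k$ edges, we obtain kernels with
\begin{itemize}
\item $\Ot(k^2)$ edges for \textsc{Planar Steiner Tree}, in place of $\Oh(k^{142})$;
\item $\Ot(k^3)$ edges for \textsc{Planar Steiner Forest}, in place of $\Oh(k^{426})$;
\item $\Ot(k^5)$ edges for \textsc{Planar Edge Multiway Cut}, in place of $\Oh(k^{568})$.
\end{itemize}
\end{abstract}

\section{Introduction}\label{sec:intro}

A kernel for a parameterized problem is a polynomial-time algorithm that shrinks every instance to a size
depending on the parameter alone. Once a problem is known to have a polynomial kernel, the next question
is the degree of the polynomial. On planar graphs, bidimensionality gives linear kernels for many problems
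whose solutions are spread over the whole graph~\cite{FLST}. \textsc{Steiner Tree} is not such a problem:
a graph may contain a huge grid and still have a small solution.

Pilipczuk, Pilipczuk, Sankowski, and van Leeuwen~\cite{PPSL} gave the first polynomial kernels for
\textsc{Steiner Tree}, \textsc{Steiner Forest}, and \textsc{Edge Multiway Cut} on planar graphs.
All three come from one sparsification theorem, whose size bound has degree $142$.
They conjectured that the right degree is $2$. To our knowledge, their bound has not been improved since.
In this paper we show that the degree is indeed $2$, at the cost of a polylogarithmic factor.

\subsection{Reading guide}
Section~\ref{ss:results} states the results and Section~\ref{ss:discussion} their limitations.
Section~\ref{sec:overview} outlines the proof of the main theorem, which occupies
Sections~\ref{sec:prelim}--\ref{sec:finish}. The kernels are derived in Section~\ref{sec:apps}.

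\subsection{Results}\label{ss:results}

\noindent\textbf{The Main Theorem.}
Following~\cite{PPSL}, a \emph{brick} is a connected plane graph $B$ whose outer face is bounded by a simple
cycle $\prm B$. We call the length of $\prm B$ the \emph{perimeter} of $B$.

\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $c$ with the following property. Given an unweighted brick $B$ of perimeter $k$,
one can deterministically find in $\Oh(k^{142}|V(B)|)+k^{\Oh(1)}$ time a subgraph $H$ of $B$ such that
\begin{enumerate}[(i)]
\item $\prm B\subseteq H$,
\item $H$ has $\Oh(k^2\log^c k)$ edges, and
\item every set $S\subseteq V(\prm B)$ has an optimal Steiner tree in $B$ that is contained in $H$.
\end{enumerate}
\end{theorem}

We call a subgraph with properties (i) and (iii) a \emph{sparsifier} of $B$.
Theorem~1.1 of~\cite{PPSL} finds a sparsifier with $\Oh(k^{142})$ edges in $\Oh(k^{142}|V(B)|)$ time.
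Our size bound is proved independently of that theorem; we use it only as a preprocessing step, to make
the running time linear in $|V(B)|$.

The exponent $2$ cannot be lowered. In a square grid, each row and each column is the only shortest path
between its ends, so a sparsifier must keep all $\Omega(k^2)$ edges.

If only small trees have to be preserved, the dependence on the perimeter becomes linear.

\begin{corollary}\label{cor:small}
Given a brick $B$ of perimeter $p$ and an integer $R\ge2$, one can find in polynomial time a subgraph with
$\Oh(pR\log^c R)$ edges that contains $\prm B$ and an optimal Steiner tree for every $S\subseteq V(\prm B)$
whose optimal Steiner trees have at most $R$ edges.
\end{corollary}

\noindent\textbf{Applications of Theorem~\ref{thm:main}.}
We write $\Ot$ to hide factors polylogarithmic in $k$.

\begin{theorem}\label{thm:apps}
Given an unweighted instance whose optimal solutions have $k$ edges, one can find in polynomial time
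an edge set that contains an optimal solution and has size
\begin{enumerate}[(a)]
\item $\Ot(k^2)$ for \textsc{Planar Steiner Tree};
\item $\Ot(k^3)$ for \textsc{Planar Steiner Forest};
\item $\Ot(k^5)$ for \textsc{Planar Edge Multiway Cut};
\item $\Ot((g+1)k^2)$ for \textsc{Steiner Tree} on a graph given with a cellular embedding of genus $g$.
\end{enumerate}
\end{theorem}

The best bounds in~\cite{PPSL} are $\Oh(k^{142})$, $\Oh(k^{426})$, $\Oh(k^{568})$, and
$\Oh((g+1)^{142}k^{142})$, respectively.

\subsection{Discussion}\label{ss:discussion}
We do not prove the conjectured bound $\Oh(k^2)$ itself, and we do not know whether a logarithmic factor is
necessary. Our constants are very large and we have not optimized them. The proof gives $c<5\cdot10^7$.
The degree of the additive term $k^{\Oh(1)}$ in the running time is of the same order, so our improvement
concerns the size of the sparsifier and not the time needed to find it.
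The grid shows optimality only for sparsifiers; it does not rule out smaller kernels of other kinds.
We do not treat the edge-weighted variant of~\cite{PPSL}.

\subsection{Related work}
Such\'y~\cite{Suchy} extended the kernel of~\cite{PPSL} to the number of non-terminal vertices as the parameter.
Jansen, Pilipczuk, and van Leeuwen~\cite{JPL} developed a variant of the sparsification for vertex-deletion problems.
If only the distances between $k$ vertices of a face matter, and the output may be any edge-weighted planar graph,
then size $\Oh(k^2)$ is known to suffice~\cite{GHP}.

We build on the study of distance patterns. Li and Parter~\cite{LP} showed that the vertices of an unweighted
planar graph have only $\Oh(k^3)$ different vectors of distances to a face of length $k$, up to additive constants.
Mozes, Wallheimer, and Weimann~\cite{MWW} studied the geometry of these patterns.
Recently, Fredslund-Hansen, Mozes, and Weimann~\cite{FMW} obtained the tight bound $\Oh(k^2)$ and connected it
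to the weakly separated families of Leclerc and Zelevinsky~\cite{LZ}.
Lemma~\ref{lem:count} below is a small extension of their observation.

From~\cite{PPSL} we take the recursion on subbricks and the idea of hiding subtrees under mountains.
Our Theorem~\ref{thm:range} is a local form of their Mountain Range Theorem, with a new proof.
Cutting a graph open along a tree, and cutting along shortcuts, come from the approximation schemes of
Klein~\cite{Klein} and of Borradaile, Klein, and Mathieu~\cite{BKM}.
Our two sampling arguments follow the method of Clarkson and Shor~\cite{CS}.

\section{Overview of the proof}\label{sec:overview}

The proof has two independent parts.

\medskip\noindent\textbf{Reducing to trees with few leaves (Sections~\ref{sec:mountains} and~\ref{sec:gates}).}
An optimal tree with many leaves consists of a bounded number of paths, with small subtrees hanging from them.
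We enclose the small subtrees, and all but a bounded number of their attachment points, in subbricks along
the boundary. The squares of the perimeters of these subbricks sum to at most $k^2/2$, so recursing on them
costs only a constant factor. Outside them, it suffices to preserve trees with at most $t$ leaves,
for an absolute constant $t$. For such trees the algorithm is greedy: it deletes vertices until every
remaining one is indispensable for some set of at most $t$ terminals.

\medskip\noindent\textbf{Counting indispensable vertices (Sections~\ref{sec:patterns} and~\ref{sec:few}).}
We bound their number by induction on $t$. For $t=2$ they have distinct distance patterns, so there are $\Oh(k^2)$ of them.
For larger $t$, consider those trees in which the indispensable vertex and the branch vertices span about $\rho$ edges.
Such a tree is a small core with some legs. Cores with similar patterns are close in the graph, and there are only
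$\Oh(k^2/\rho^2)$ patterns at precision $\rho$. Hence a connected subgraph with $\Oh(k^2/\rho)$ edges passes near all cores.
After cutting along it, every core is near the boundary.

We then cut all legs near their cores. One path of length $\Oh(\rho)$ cuts all legs that start near a given
boundary vertex and head in a given direction, and a zone theorem bounds the total number of directions.
The trees are now small, so we can distribute them among bricks of perimeter $\Oh(\rho)$ and total perimeter
$\Ot(k^2/\rho)$. There we cut through the cores, which reduces the number of leaves.
The squares of the final perimeters sum to $\Ot(k^2)$, as the induction requires.

\section{Preliminaries}\label{sec:prelim}

Graphs are undirected and unweighted. Loops and parallel copies of edges play no role and are deleted.
We write $|H|$ for the number of edges of $H$, $T[a,b]$ for the $a$--$b$ path in a tree or path $T$,
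and $d$ for the distance in the brick at hand. Two subgraphs \emph{meet} if they share a vertex.
The vertices of $\prm B$ are \emph{boundary vertices}, and the others are \emph{inner}.
An \emph{arc} is a subpath of $\prm B$. A \emph{chord} is a path with distinct ends on $\prm B$ and with no edge or
internal vertex on $\prm B$. A \emph{subbrick} consists of a cycle and everything it encloses.

We often use the \emph{crossing property}: if $s_1,s_2,s_3,s_4$ lie on the boundary of a brick in this cyclic order,
then every $s_1$--$s_3$ walk meets every $s_2$--$s_4$ walk.

\subsection{Trees and marks}
An \emph{optimal tree} for $S$ is a connected subgraph containing $S$ with the fewest edges.
A \emph{branch vertex} of a tree $T$ has degree at least $3$. A \emph{branch} at a vertex $w$ is a component of
$T-w$ together with its edge to $w$. A \emph{segment} is a maximal path whose internal vertices have degree $2$.
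The number of leaves is $2+\sum(\deg w-2)$, where the sum is over branch vertices.
\emph{Splitting} $T$ at a vertex set $X$ partitions its edges into \emph{pieces}, the maximal subtrees that have
no non-leaf vertex in $X$.

\begin{definition}
A \emph{full tree} of a brick $B$ is a tree with at least one edge whose boundary vertices are exactly its leaves,
and which is optimal for its set of leaves. A \emph{marked tree} is a full tree $T$ with a non-leaf vertex $v$,
its \emph{mark}, that lies on every optimal tree for the leaves of $T$.
Its \emph{core} is the smallest subtree containing $v$ and all branch vertices.
\end{definition}

A full tree has fewer than $|\prm B|$ edges. (Our cores are unrelated to the core face of~\cite{PPSL}.)

\subsection{Cutting a brick}
We cut a brick $B$ along a connected subgraph $K\supseteq\prm B$ in two ways.

To \emph{divide} $B$ along a path $Z$ with distinct ends on $\prm B$, let $K=\prm B\cup Z$.
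This graph is $2$-connected, and we replace $B$ by the subbricks bounded by its inner faces.

To \emph{cut $B$ open} along an arbitrary $K$, choose a spanning forest $F$ of $K$ with exactly one boundary vertex
in each component, and slit the plane along $F$, doubling its edges. The result is a single brick of perimeter
$|\prm B|+2|F|\le2|K|$, whose boundary vertices are the copies of the vertices of $K$.
It maps onto $B$, and every vertex outside $K$ has exactly one preimage.

\begin{lemma}\label{lem:cut}
Cut $B$ along $K$ in either way. Let $T$ be an optimal tree for $S\subseteq V(\prm B)$, and split it at $V(K)$.
\begin{enumerate}[(a)]
\item Every piece that is not an edge of $K$ lifts to a full tree of one of the new bricks. Replacing any of these
pieces by images of other optimal trees for the same leaves gives an optimal tree for $S$.
\item Suppose that $T$ has a mark $v\notin V(K)$. Then the piece $T'$ containing $v$ is a marked tree with mark $v$,
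and the distance from $v$ to the new boundary is at most $d(v,V(K))$.
If $K$ misses the core of $T$, then the core and the number of leaves are unchanged.
Otherwise, $T'$ has a smaller core and fewer leaves, and one of its leaves lies in the core of $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
The non-leaf vertices of a piece avoid $K$ and its leaves lie on $K$, so the piece lifts to a new brick.
Replacing pieces by connected subgraphs containing their leaves keeps $S$ connected. This gives (a).
After such a replacement of $T'$ the tree still contains $v$, and $v$ lies in no other piece, so $v$ is a mark of $T'$.
A shortest path from $v$ to $V(K)$ lifts as well.
Finally, the core is the union of the paths from $v$ to the branch vertices. If $K$ meets one of these paths,
then its first vertex in $K$ is a leaf of $T'$, and its last vertex is no longer a branch vertex.
\end{proof}

A brick is \emph{$R$-tight} if any two boundary vertices at distance at most $R$ are joined by an arc of length
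less than $10R$. Here $R$ is a positive integer.

\begin{lemma}\label{lem:tight}
A brick of perimeter $p$ can be repeatedly divided, in polynomial time, into $R$-tight subbricks of total perimeter at most $2p$.
\end{lemma}
\begin{proof}
If a current brick is not $R$-tight, divide it along a path of length at most $R$ whose ends split the boundary into
arcs of lengths $a,b\ge10R$. The new bricks on the two sides of the path have total perimeter at most $a+R$ and $b+R$,
respectively. So the total perimeter grows by at most $2R$. The potential $\sum_i\max(0,|\prm B_i|-5R)$ drops by
at least $3R$, since a term $a+b-5R$ is replaced by terms with sum at most $a+b-8R$.
Hence there are at most $p/(3R)$ steps.
\end{proof}

\begin{lemma}\label{lem:local}
Given an $R$-tight brick $B$ of perimeter $p$, one can construct in polynomial time bricks $B_i\supseteq B$,
each of perimeter at most $100R$ and of total perimeter $\Oh(p)$, such that subsets of $V(B)$ have the same optimal trees in $B_i$ as in $B$,
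and every full tree of $B$ with at most $R$ edges is a full tree of some $B_i$.
\end{lemma}
\begin{proof}
If $p\le100R$, take $B$ itself. Otherwise, consider the arcs $W$ of length $30R$ that start at every $10R$-th boundary vertex.
By tightness, the leaves of a full tree with at most $R$ edges all lie on one such arc.
For each $W$, join its ends by a new path of length $30R+1$, drawn in the outer face so that it forms the new outer cycle
together with $W$. No optimal tree for a subset of $V(B)$ uses the new path, because $W$ is shorter.
\end{proof}

\section{Mountains and skylines}\label{sec:mountains}

Fix a brick $B$ and an arc $W$ from $l$ to $r\ne l$, called the \emph{base}. Let $\overline W$ be the other $l$--$r$ arc.
We picture $W$ at the bottom. A \emph{roof} is an $l$--$r$ path $\Gamma$ that uses no edge or internal vertex of $\overline W$.
Let $\Omega(\Gamma)$ be the subgraph of $B$ lying on or between $W$ and $\Gamma$, and let $B(\Gamma)$ be the subbrick
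bounded by $\Gamma\cup\overline W$.

An \emph{arch} is a chord with both ends, its \emph{feet}, on $W$. Extending an arch along $W$ to $l$ and $r$ gives a roof.
Every subgraph $U\supseteq W$ has an uppermost $l$--$r$ path, on or below which all $l$--$r$ paths of $U$ lie.
The \emph{skyline} of a family of arches is the uppermost $l$--$r$ path $\Gamma$ in the union of $W$ and the arches.
Thus $\Gamma$ is a roof, $\Omega(\Gamma)$ contains all the arches, and each edge of $\Gamma$ belongs to $W$ or to one of them.

\begin{definition}
Let $C$ be an arch with feet $a,b$. A path is \emph{under} $C$ if it lies in the subbrick bounded by $C\cup W[a,b]$.
Let $yy'$ be an edge of $C$ with $y$ closer to $a$, and consider the paths $Z$ under $C$ from a vertex $q\in C[a,y]$ to
a vertex $q'\in C[y',b]$. The edge is \emph{steep} if all these paths satisfy $|Z|>|C[q,y]|$, or if all of them satisfy
$|Z|>|C[y',q']|$. A \emph{mountain} is an arch whose edges are all steep.
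\end{definition}

The next lemma is the counterpart of~\cite[Lemma~6.2]{PPSL}.

\begin{lemma}\label{lem:subtree}
Let $w$ be a branch vertex of a full tree $T$, and let $Y$ be the union of all but one of the branches at $w$.
Suppose that the leaves of $Y$ lie on $W$, that $a$ and $b$ are the first and the last of them, and that some leaf $s$ of $T$
lies outside $W[a,b]$. Then $C=T[a,b]$ contains $w$ and is a mountain.
\end{lemma}
\begin{proof}
If $a$ and $b$ were in the same branch, then $C$ would miss the path from $s$ to a leaf in another branch of $Y$,
against the crossing property. So $w\in C$.

By symmetry, it suffices to consider an edge $yy'$ of $C[a,w]$. Let $Z$ be a path under $C$ from $q\in C[a,y]$ to $q'\in C[y',b]$.
Let $x$ be a branch vertex strictly between $q$ and $y'$. As $x\ne w$, there is a path in $Y$ from $x$ to a leaf
that meets $C$ only in $x$. This leaf lies on $W[a,b]$, so the path is under $C$, and it meets $Z$ by the crossing property.
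Therefore, deleting the edges of $C[q,y']$ from $T$ and adding $Z$ keeps all leaves connected. Hence $|Z|\ge|C[q,y']|>|C[q,y]|$.
\end{proof}

\begin{lemma}\label{lem:under}
Let $\Gamma$ be a roof and let $C\subseteq\Omega(\Gamma)$ be an arch with feet $a,b$, where $a$ precedes $b$ on $W$.
Let $yy'$ be a common edge of $C$ and $\Gamma$, where $y$ precedes $y'$ on $\Gamma$. Then $y$ precedes $y'$ on $C$, and
every path in $\Omega(\Gamma)$ from $\Gamma[l,y]$ to $\Gamma[y',r]$ has a subpath under $C$ from $C[a,y]$ to $C[y',b]$.
\end{lemma}
\begin{proof}
Extend $C$ to a roof $\widehat C$. As $\widehat C$ lies on or below $\Gamma$, the two paths visit their common vertices in the same order,
and $yy'$ is a bridge of the subgraph lying on or between them. Deleting this bridge leaves a left part, which contains
$\Gamma[l,y]\cup\widehat C[l,y]$, and a right part, which contains $\Gamma[y',r]\cup\widehat C[y',r]$.
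Every edge of $\Omega(\Gamma)$ outside these parts is under $C$.
On the given path, let $q'$ be the first vertex in the right part, and let $q$ be the last vertex before $q'$ in the left part.
The subpath from $q$ to $q'$ is as required.
\end{proof}

Let $\Gamma$ be a roof and let $d_\Omega$ denote the distance in $\Omega(\Gamma)$.
An edge $yy'$ of $\Gamma$, with $y$ first, is \emph{rising} if $d_\Omega(x,y)<d_\Omega(x,z)$ for all $x\in\Gamma[l,y]$ and
$z\in\Gamma[y',r]$. It is \emph{falling} if $d_\Omega(y',z)<d_\Omega(x,z)$ for all such $x,z$.
It is \emph{monotone} if it is rising or falling.

\begin{theorem}[Local Range Theorem]\label{thm:range}
Let $\Gamma$ be a roof.
\begin{enumerate}[(a)]
\item If an edge of $\Gamma$ lies on $W$, or is a steep edge of an arch in $\Omega(\Gamma)$, then it is monotone.
\item Every subpath $\Gamma[x,z]$ has at most $2d_\Omega(x,z)$ monotone edges.
\end{enumerate}
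In particular, the skyline of any family of mountains satisfies $|\Gamma[x,z]|\le2d_\Omega(x,z)$ for all $x,z\in\Gamma$,
and so $|\Gamma|\le2|W|$.
\end{theorem}
\begin{proof}
A common edge of $\Gamma$ and $W$ is a bridge of $\Omega(\Gamma)$, and hence rising.
Let $yy'$ be a steep edge of $C$, say of the first kind. By Lemma~\ref{lem:under}, a shortest $x$--$z$ path in $\Omega(\Gamma)$
has a subpath under $C$ from some $q\in C[a,y]$ to $C[y',b]$. Thus
$d_\Omega(x,z)>d_\Omega(x,q)+|C[q,y]|\ge d_\Omega(x,y)$, and the edge is rising. The second kind is symmetric.

For (b), the values of $d_\Omega(x,\cdot)$ at the first endpoints of the rising edges of $\Gamma[x,z]$ are strictly increasing
and smaller than $d_\Omega(x,z)$. So there are at most $d_\Omega(x,z)$ rising edges, and likewise for falling edges.
\end{proof}

\begin{lemma}\label{lem:findroof}
One can find in polynomial time a roof $\Gamma$ such that $|\Gamma|\le2|W|$ and $\Omega(\Gamma)$ contains all mountains.
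\end{lemma}
\begin{proof}
Let $U$ be $B$ without the edges and internal vertices of $\overline W$. While the uppermost $l$--$r$ path $\Gamma$ of $U$
has an edge that is not monotone, delete that edge from $U$. By Theorem~\ref{thm:range}(a), $U$ always contains $W$ and all mountains.
At the end, Theorem~\ref{thm:range}(b) gives $|\Gamma|\le2|W|$.
\end{proof}

\section{Taming caterpillars}\label{sec:gates}

Mountains hide small subtrees, but not the vertices at which these subtrees attach to a long path.
To hide those as well, we need a second kind of arch.

\subsection{Gates}

\begin{definition}
A subpath $X$ of an arch $C$ is \emph{taut} if $d(q,q')\ge|C[q,q']\cap X|$ for all $q,q'\in C$.
A \emph{gate} is an arch partitioned into three consecutive taut paths $P,M,Q$, each possibly without edges.
We call $M$ its \emph{lintel}.
\end{definition}

Directly from the definitions, all edges of $P$ and $Q$ are steep. If $P$ or $Q$ has no edges, then the gate is a mountain.

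We use a theorem of Chv\'atal and Lov\'asz~\cite{CL}: every finite loopless digraph has an independent set from which
each vertex can be reached by a directed path with at most two edges.

\begin{theorem}[Gate Range Theorem]\label{thm:gates}
The skyline of any family of gates has length at most $24|W|$.
\end{theorem}
\begin{proof}
Form a digraph on the gates, with an edge from $C$ to $C'\ne C$ whenever $C$ meets the lintel of $C'$.
Let $\mathcal I_0$ be an independent set as above. Let $\mathcal I_j$ be the set of gates reachable from $\mathcal I_0$ in at
most $j$ steps, and let $\Gamma_j$ be its skyline. We have to bound $|\Gamma_2|$.

We first show that $|\Gamma_0|\le6|W|$. At most $2|W|$ edges of $\Gamma_0$ are monotone. Every other edge lies in the lintel
of a gate of $\mathcal I_0$ that is not a mountain. Such a lintel misses $W$ and all other gates of $\mathcal I_0$.
Its vertices therefore have degree $2$ in the union, and it lies entirely on $\Gamma_0$.
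Let $M_1,\dots,M_h$ be these lintels in their order along $\Gamma_0$, and let $C_i=P_iM_iQ_i$ be their gates.

Let $\Gamma'$ be the skyline of the gates $C_i$ with $i$ odd. It lies on or below $\Gamma_0$, so it contains the odd lintels,
in the same order. Its other edges are steep or lie on $W$, so there are at most $2|W|$ of them by Theorem~\ref{thm:range}.
For even $i$, let $V_i$ be the part of $\Gamma'$ from the end of $M_{i-1}$ to the start of $M_{i+1}$, or to $r$ if $i=h$.
The path $V_i$ lies in $\Omega(\Gamma_0)$, joins vertices of $\Gamma_0$ on opposite sides of $M_i$, and misses $M_i$.
By Lemma~\ref{lem:under} it meets both $P_i$ and $Q_i$, so $|V_i|\ge|M_i|$ because $M_i$ is taut.
Hence the even lintels have total length at most $2|W|$. The same argument bounds the odd ones, and $|\Gamma_0|\le6|W|$ follows.

Now let $j\in\{0,1\}$. The lintel of every gate $PMQ$ in $\mathcal I_{j+1}$ has a vertex in $\Omega(\Gamma_j)$.
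The edges of the gate outside $\Omega(\Gamma_j)$ form arches of the brick $B(\Gamma_j)$ with base $\Gamma_j$,
and none of these arches has edges in both $P$ and $Q$. Each of them thus consists of at most two taut paths, and is a mountain.
The skyline of all these mountains is $\Gamma_{j+1}$, so $|\Gamma_{j+1}|\le2|\Gamma_j|$. Therefore $|\Gamma_2|\le24|W|$.
\end{proof}

\subsection{The decomposition}

\begin{theorem}\label{thm:decomp}
Let $t_0=16\cdot10^6$. Let $B$ be a brick of perimeter $k\ge10^6$ in which any two boundary vertices $x,y$ are joined by an arc
of length at most $3d(x,y)$. One can find in polynomial time a connected subgraph $K\supseteq\prm B$ and subbricks $B_1,\dots,B_h$ such that
\begin{enumerate}[(i)]
\item $|K|=\Oh(k)$ and $\sum_i|\prm B_i|^2\le k^2/2$;
\item every $S\subseteq V(\prm B)$ has an optimal tree such that, after splitting it at $V(K)$, each piece has at most $t_0$ leaves
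or is contained in some $B_i$.
\end{enumerate}
\end{theorem}
\begin{proof}
To break ties, give the $i$-th edge of $B$ the weight $1+2^{-i}$, for $i\ge1$. The \emph{canonical tree} for a vertex set is the unique
connected subgraph of minimum weight that contains it. It is an optimal tree.
For two vertices it is a path, the \emph{canonical path}, which can be found in polynomial time.

Let $\sigma=\lfloor k/10^6\rfloor$. Partition the boundary vertices into $m=\lceil k/\sigma\rceil\le2\cdot10^6$ arcs with at most
$\sigma$ vertices each, called \emph{intervals}. A \emph{window} is an arc of length $12\sigma$ that starts at the first vertex of an interval.
For each window $W$, let $\Gamma'_W$ be the roof given by Lemma~\ref{lem:findroof} for the base $W$.
In the brick $B(\Gamma'_W)$ with base $\Gamma'_W$, list all gates whose three parts are canonical paths of $B$.
Each is determined by four vertices, so this takes polynomial time. Let $\Gamma_W$ be their skyline.
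By Theorem~\ref{thm:gates}, $|\Gamma_W|\le48|W|$.

Let $K=\prm B\cup\bigcup_W\Gamma_W$. Let $B_1,\dots,B_h$ be the subbricks bounded by the inner faces of the graphs $W\cup\Gamma_W$.
Those coming from one window have total perimeter at most $49|W|=588\sigma$. Hence $|K|=\Oh(k)$, and
\[
\sum_i|\prm B_i|^2\le m(588\sigma)^2\le345744\,\sigma(k+\sigma)\le k^2/2 .
\]

For (ii), take the canonical tree for $S$ and split it at $V(\prm B)$. Let $T$ be one of the resulting full trees.
Call a vertex \emph{covered} if it lies in $\Omega(\Gamma_W)$ for some window $W$. When $T$ is split at $V(K)$, a piece with
a covered non-leaf vertex is contained in some $B_i$. So it suffices to prove that
\begin{equation}\label{eq:uncovered}
2+\sum_{w}(\deg_T w-2)\le8m,
\end{equation}
where $w$ ranges over the uncovered branch vertices of $T$.

Call the first and the last leaf of $T$ in each interval \emph{anchors}, and let $T_0$ be the subtree spanned by the anchors.
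It has at most $2m$ leaves. A \emph{twig} is a branch of $T$ at a vertex of $T_0$, its \emph{root}, that has no edge of $T_0$.
A twig $Y$ lies in a face of $T_0\cup\prm B$, which is bounded by an arc between consecutive anchors and by their path in $T_0$.
This arc contains a leaf that is not an anchor, so the two anchors belong to a single interval $I_Y$, which contains the arc.
Replacing $Y$ by $I_Y$ keeps all leaves connected, so $|Y|\le\sigma$. By Lemma~\ref{lem:subtree}, if a window $W$ contains $I_Y$,
then every branch vertex of $Y$ other than its root lies on a mountain with base $W$, and hence in $\Omega(\Gamma'_W)$.

\begin{claim}\label{cl:twigs}
Let $Y,Y'$ be distinct twigs with roots $u,u'$. Suppose that $u=u'$, or that $u$ and $u'$ are internal vertices of one segment of $T_0$
with no branch vertex of $T$ strictly between them. Then $u$ is covered.
\end{claim}
\begin{proof}
If $u\ne u'$, then $T[u,u']$ lies on the path between the two anchors of $I_Y$ and can be replaced by $I_Y$. So $|T[u,u']|\le\sigma$.
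Let $C$ be a path in $T$ from a leaf of $T$ in $Y$ to one in $Y'$. Then $|C|\le3\sigma$, so its ends are joined by an arc of length
at most $9\sigma$. Hence some window $W$ contains both $I_Y$ and $I_{Y'}$.

If $u\in\Omega(\Gamma'_W)$, we are done. Otherwise, follow $C$ from $u$ in both directions until it first reaches $\Gamma'_W$.
This gives an arch $C'$ of $B(\Gamma'_W)$ in which no internal vertex other than $u$ and $u'$ is a branch vertex of $T$.
So $C'$ consists of at most three paths $X$, each contained in a segment of $T$. Each $X$ is canonical, since it could otherwise be replaced
by a lighter path. Each $X$ is taut, since for $q,q'\in C'$ the edges of $C'[q,q']\cap X$ can be replaced in $T$ by a shortest $q$--$q'$ path.
Thus $C'$ is one of the listed gates, and $u\in\Omega(\Gamma_W)$.
\cqed\end{proof}

Consequently, every uncovered branch vertex lies in $T_0$ and is the root of at most one twig.
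Moreover, each of the fewer than $4m$ segments of $T_0$ has at most one uncovered branch vertex of $T$ in its interior.
These vertices contribute less than $4m$ to the sum in~\eqref{eq:uncovered}. The branch vertices of $T_0$ contribute at most $2m-2$
through their degrees in $T_0$, and at most $2m-2$ through their twigs. This proves~\eqref{eq:uncovered}.
\end{proof}

\section{Distance patterns}\label{sec:patterns}

Let $B$ be a brick of perimeter $p$, and orient $\prm B$. For a vertex $x$, define $f_x(s)=d(x,s)$ for $s\in V(\prm B)$.
The \emph{pattern} of $x$ is $f_x$ up to an additive constant. Its \emph{pattern on} $S\subseteq V(\prm B)$ is the restriction of $f_x$ to $S$,
again up to an additive constant. With $\osc g=\max g-\min g$, define the pseudometric
\[
\pi(x,y)=\osc(f_x-f_y)\le\min\{2d(x,y),\,p\}.
\]
A function on $V(\prm B)$ has an \emph{up-step} or a \emph{down-step} at a boundary edge if it increases or decreases along that edge.
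The steps of $f_x-f_y$ have size at most $2$. The following is the well-known Monge property of planar distances.

\begin{lemma}\label{lem:unimodal}
The function $g=f_x-f_y$ is monotone on both arcs between any point where it is minimal and any point where it is maximal.
In particular, it has no four steps that alternate between up and down in cyclic order, and each of its nonempty proper sublevel sets is the vertex set of an arc.
\end{lemma}
\begin{proof}
Otherwise there are $s_1,s_2,s_3,s_4$ in cyclic order such that $g(s_1)$ and $g(s_3)$ are both smaller than $g(s_2)$ and $g(s_4)$.
By the crossing property, a shortest path from $x$ to some $s\in\{s_1,s_3\}$ meets a shortest path from $y$ to some $s'\in\{s_2,s_4\}$.
Exchanging their final parts gives $d(x,s')+d(y,s)\le d(x,s)+d(y,s')$. This says $g(s')\le g(s)$, a contradiction.
\end{proof}

\subsection{Counting patterns}

Two $j$-element subsets $A,A'$ of a cyclically ordered set are \emph{weakly separated} if no four elements in cyclic order belong alternately
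to $A\setminus A'$ and $A'\setminus A$. We use the following bound of Scott~\cite{Scott}; see also~\cite{LZ,OPS}.

\begin{theorem}[\cite{Scott}]\label{thm:scott}
A family of pairwise weakly separated $j$-element subsets of an $n$-element set has at most $j(n-j)+1$ members.
\end{theorem}

\begin{lemma}[cf.~\cite{FMW}]\label{lem:count}
Let $X\subseteq V(B)$, and let $S=\{s_1,\dots,s_h\}\subseteq V(\prm B)$ be listed in cyclic order, with $s_{h+1}=s_1$.
Suppose that for each $i$ there are integers $a_i,n_i$ with $a_i\le f_x(s_{i+1})-f_x(s_i)\le a_i+n_i$ for all $x\in X$. Let $n=\sum_in_i$.
Then the vertices of $X$ have at most $n^2/4+1$ patterns on $S$. In particular, $B$ has at most $p^2+1$ patterns.
\end{lemma}
\begin{proof}
Arrange blocks of $n_1,\dots,n_h$ elements in a cycle. Encode $x$ by the set that consists of the first $f_x(s_{i+1})-f_x(s_i)-a_i$ elements
of block $i$, for each $i$. This set determines the pattern of $x$ on $S$, and its size is always $-\sum_ia_i$.
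If the sets of $x$ and $y$ were not weakly separated, the four alternating elements would lie in four different blocks.
Then $f_x-f_y$ would have four alternating steps, contrary to Lemma~\ref{lem:unimodal}. So Theorem~\ref{thm:scott} applies.
For $S=V(\prm B)$ we may take all $n_i=2$.
\end{proof}

\begin{lemma}\label{lem:paths}
Let $S\subseteq V(\prm B)$. Distinct marks of marked paths with both ends in $S$ have distinct patterns on $S$.
\end{lemma}
\begin{proof}
Let $v,v'$ be such marks with the same pattern on $S$, say with $f_{v'}\le f_v$ on $S$.
Let $a,b\in S$ be such that all shortest $a$--$b$ paths contain $v$. Then $d(a,v')+d(v',b)\le d(a,v)+d(v,b)=d(a,b)$.
So $v'$ lies on a shortest $a$--$b$ path, and $d(a,v')=d(a,v)$. That path also contains $v$, hence $v=v'$.
\end{proof}

\begin{lemma}\label{lem:packing}
If $\lambda\ge1$ and $\pi(x,y)>\lambda$ for all distinct $x,y\in X$, then $|X|=\Oh(1+p^2/\lambda^2)$.
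\end{lemma}
\begin{proof}
We may assume that all inner faces are triangles. Indeed, in a face with boundary walk $x_1\dots x_n$, draw a cycle $x'_1\dots x'_n$ and the edges
$x_ix'_i$ and $x_ix'_{i+1}$. Repeat this $n$ times, and then add a vertex adjacent to the whole innermost cycle.
Distances between old vertices do not change: a path across the face either projects to a walk on its boundary that is no longer,
or visits the last vertex and has length more than $n$.

Partition the boundary vertices into $\Oh(1+p/\lambda)$ arcs of length at most $\lambda/4$. For each arc, at most one vertex of $X$ is within
$\pi$-distance $\lambda/4$ of it. Let $x_0$ be any other vertex of $X$. The function $\pi(x_0,\cdot)$ exceeds $\lambda/4$ on the boundary and changes
by at most $2$ along an edge. So for each positive odd $j\le\lambda/4-1$, the vertices where it equals $j$ or $j+1$ separate $x_0$ from the boundary.
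As $B$ is triangulated, they contain a cycle $C_j$ around $x_0$.

Take $x\in C_j$. There are boundary vertices $s,s'$ such that $\phi=d(\cdot,s)-d(\cdot,s')$ satisfies $\phi(x)\ge\phi(x_0)+j$.
A shortest path from $x_0$ to $s$ meets $C_j$ in a vertex $x'$, and $\phi(x')\le\phi(x_0)$.
The function $\phi$ depends only on the pattern and changes by at most $2$ along an edge, so at least $j/2$ patterns occur on $C_j$.
Summing over $j$ and counting the pattern of $x_0$, we find $\Omega(\lambda^2)$ patterns within $\pi$-distance $\lambda/4$ of $x_0$.
These sets of patterns are disjoint for distinct $x_0$, and Lemma~\ref{lem:count} finishes the proof.
\end{proof}

\subsection{Patterns near the boundary}

For a boundary vertex $o$ and an integer $D\ge1$, let $\Sigma_D(o)$ be the set of boundary edges at which $f_z-f_o$ has a step
for some vertex $z$ with $d(o,z)\le D$. A single such set can be large, but on average they are small.

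\begin{theorem}[Zone Theorem]\label{thm:zone}
Let $O$ be a set of boundary vertices at pairwise distance more than $4D$. Then
$\sum_{o\in O}|\Sigma_D(o)|=\Oh((p+D|O|)\log p)$.
\end{theorem}
\begin{proof}
By symmetry, it suffices to count the pairs $(o,e)$ such that $f_z-f_o$ has an up-step at $e$ for some $z$ with $d(o,z)\le D$.
Fix such a \emph{witness} $z$ for each pair. By Lemma~\ref{lem:unimodal}, $f_z-f_o$ has at most $2D$ up-steps.
Sample each boundary edge independently with probability $1/(4D)$. A pair $(o,e)$ \emph{survives} if $e$ is sampled and no other up-step of $f_z-f_o$ is.
This has probability at least $1/(8D)$. We show that a sample of $N$ edges leaves only $\Oh((N+|O|)\log p)$ survivors.
The theorem then follows by taking expectations.

For a boundary edge $e=ss'$, the function $\beta_e=f_{s'}-f_s$ takes values in $\{-1,0,1\}$, with extreme values at $s$ and $s'$.
By Lemma~\ref{lem:unimodal}, it has at most three steps, one of them at $e$.
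Repeatedly halve the sequence of boundary vertices, to get a binary hierarchy of arcs of depth $\Oh(\log p)$ whose leaves are single vertices.
Assign each survivor $(o,e)$ to the largest arc $I$ of the hierarchy that contains $o$ and on which $\beta_e$ is constant.
Then $e$ is not an edge of $I$, and the parent of $I$ contains a step of $\beta_e$.
So each edge $e$, and each vertex $o$, occurs in the survivors of only $\Oh(\log p)$ arcs.

Fix $I$, and order the edges outside $I$ along the boundary, starting after $I$. For each $o$, discard its first and its last survivor assigned to $I$.
It suffices to show that the remaining survivors assigned to $I$ have distinct edges.

Suppose that $(o,e)$ and $(o',e)$ remain, with $o\ne o'$. The function $h=f_o-f_{o'}$ has its minimum $-d(o,o')$ at $o$ and its maximum $d(o,o')$ at $o'$.
So it is monotone along the edges outside $I$. After exchanging $o$ and $o'$ if necessary, it is non-increasing there.
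Take survivors $(o',e_1)$ and $(o',e_2)$ assigned to $I$ with $e_1<e<e_2$. Let $z_1,z_2$ be their witnesses, let $z$ be the witness of $(o,e)$, and put
\[
F_i=f_z-f_{z_i}=h+(f_z-f_o)-(f_{z_i}-f_{o'})\qquad(i=1,2).
\]
The function $h$ has no step at $e_1$, $e$, or $e_2$, because $\beta_{e_1}$, $\beta_e$, and $\beta_{e_2}$ are constant on $I$.
All three edges are sampled, so survival implies that $F_i$ has an up-step at $e$ and a down-step at $e_i$.
By Lemma~\ref{lem:unimodal}, $F_1$ attains its minimum at a vertex $s_1$ between $e_1$ and $e$, and $F_2$ attains its maximum at a vertex $s_2$
between $e$ and $e_2$. Since $|F_i-h|\le2D$ everywhere,
\[
h(s_1)\le F_1(o)+2D\le h(o)+4D<0,\qquad h(s_2)\ge F_2(o')-2D\ge h(o')-4D>0 .
\]
This is impossible, as $s_1$ precedes $s_2$ and $h$ is non-increasing.
\end{proof}

\section{Trees with few leaves}\label{sec:few}

In this section $t$ is fixed, and hidden constants may depend on it. The constructions serve only the analysis; the algorithm does not perform them.

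\begin{theorem}\label{thm:marks}
Let $t\ge2$. In a brick of perimeter $p$, only $\Oh(p^2\log^{3(t-2)}p)$ vertices are marks of marked trees with at most $t$ leaves.
\end{theorem}

\subsection{Locating the cores}

Let $T$ be a marked tree with at least three leaves whose core has at most $\rho$ edges. The \emph{leg} of a leaf $s$ is the segment ending in $s$;
let $\ell(s)$ be its length. Let $x\in T$ be a branch vertex, or any vertex outside this leg.
The leg can be replaced by any path from $s$ to $x$. So legs are shortest paths, and for every branch vertex $u$,
\begin{equation}\label{eq:leg}
d(u,s)\le|T[u,s]|\le\ell(s)+\rho\le d(x,s)+\rho .
\end{equation}

\begin{lemma}\label{lem:star}
Let $u$ and $u'$ be branch vertices of two marked trees whose cores have at most $\rho$ edges. Then $d(u,u')\le3\pi(u,u')+6\rho$.
\end{lemma}
\begin{proof}
Let $T$ be the tree of $u$, and put $\varepsilon=\pi(u,u')+\rho$. Summing over the leaves $s$ of $T$, optimality gives
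\[
\sum_s d(u',s)\ge|T|\ge\sum_s\ell(s)\ge\sum_s\bigl(d(u,s)-\rho\bigr).
\]
So $f_{u'}-f_u\ge-\rho$ at some leaf, and hence $f_{u'}-f_u\ge-\varepsilon$ everywhere. By symmetry, $|f_u-f_{u'}|\le\varepsilon$.

Choose three leaves in different branches at $u$. Their paths to $u$ divide $B$ into three subbricks, one of which contains $u'$.
A shortest path from $u'$ to the chosen leaf $a$ outside that subbrick meets $T[u,b]$ in a vertex $x$, for another chosen leaf $b$. By~\eqref{eq:leg},
\begin{align*}
d(u',x)&=d(u',a)-d(x,a)\le\varepsilon+\rho,\\
d(u,x)&\le|T[u,b]|-d(x,b)\le d(u,b)+\rho-d(u',b)+d(u',x)\le2(\varepsilon+\rho).
\end{align*}
Adding the two inequalities proves the lemma.
\end{proof}

\subsection{Cutting the legs}\label{ss:legs}

In this subsection $\rho\ge1$ is an integer, $\lambda=12\rho$, and $B$ is a $44\lambda$-tight brick of perimeter $p$.
A marked tree is \emph{shallow} if its core has at most $\rho$ edges and its mark is within distance $10\rho$ of $\prm B$.

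Declare every $\rho$-th boundary vertex a \emph{peg}. Assign each shallow tree to a peg within distance $11\rho$ of its mark.
This peg is within distance $\lambda$ of the whole core. Write $\Sigma(o)=\Sigma_{11\lambda}(o)$.
By tightness, the pegs can be partitioned into $\Oh(1)$ sets in which all distances exceed $44\lambda$. So Theorem~\ref{thm:zone} gives
\begin{equation}\label{eq:zone}
\sum_{\text{pegs }o}|\Sigma(o)|=\Oh(p\log p).
\end{equation}
(If $p\le\rho$, there is only one peg and this is trivial.)

\begin{lemma}\label{lem:shallowpaths}
Only $\Oh(p\rho\log p)$ vertices are marks of marked paths that have an end within distance $\rho$ of the mark.
\end{lemma}
\begin{proof}
For $p\le\rho$ this follows from Lemmas~\ref{lem:count} and~\ref{lem:paths}, so let $p>\rho$. The paths in question are shallow.
Fix a peg $o$. By tightness, each path assigned to $o$ has an end in the set $N$ of boundary vertices within $440\lambda$ of $o$ along $\prm B$.
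Partition the boundary vertices into $\Oh(1+|\Sigma(o)|/\lambda)$ arcs $J$, each with at most $\lambda$ edges of $\Sigma(o)$.

Fix $J$. Apply Lemma~\ref{lem:count} to $S=N\cup V(J)$ and the set $X$ of vertices within distance $\lambda$ of $o$.
We may take $n_i=0$ if $s_is_{i+1}$ is a boundary edge outside $\Sigma(o)$, and $n_i=2$ for the $\Oh(\lambda)$ other boundary edges.
For the at most two remaining pairs we may take $n_i=4\lambda$. So $X$ has $\Oh(\lambda^2)$ patterns on $S$.
By Lemma~\ref{lem:paths}, the paths assigned to $o$ whose other end is in $J$ have $\Oh(\lambda^2)$ marks.
Now sum over $J$ and $o$, using~\eqref{eq:zone}.
\end{proof}

\begin{lemma}\label{lem:legs}
There is a connected subgraph $K\supseteq\prm B$ with $|K|=\Oh(p\log^2p)$ such that, in every shallow tree with at least three leaves,
each leg meets $K$ within $56\lambda$ edges of its branch vertex.
\end{lemma}
\begin{proof}
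Legs end on $\prm B$, so only \emph{long} legs, of length more than $10\lambda$, need attention.
Fix a peg $o$, and consider the long legs of the trees assigned to it. Say that leg $i$ belongs to the tree $T_i$ and runs from the branch vertex $u_i$
to the leaf $s_i$. Let $z_i$ be its vertex at distance $10\lambda$ from $u_i$, and put $g_i=f_{z_i}-f_o$.
Since $d(o,u_i)\le\lambda$, we have $d(o,z_i)\le11\lambda$. Together with~\eqref{eq:leg}, we get
\[
g_i(s_i)\le-9\lambda,\qquad g_i(o)\ge0,\qquad g_i(s)\ge-2\lambda\quad\text{for every other leaf $s$ of $T_i$.}
\]
An arc $A$ \emph{fits} leg $i$ if $\{g_i\le-6\lambda\}\subseteq V(A)\subseteq\{g_i<-2\lambda\}$.
Such an arc contains $s_i$ and no other leaf of $T_i$.

\begin{claim}\label{cl:arcs}
There are $\Oh(|\Sigma(o)|\lambda^{-1}\log p)$ arcs such that each of these legs is fitted by one of them.
\end{claim}
\begin{proof}
Fitting depends only on two sublevel sets, which are arcs. So it suffices to consider at most $p^4$ legs.
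For each of the $4\lambda$ integers $\tau$ with $-6\lambda\le\tau<-2\lambda$, the set $\{g_i\le\tau\}$ is an arc that avoids $o$.
It is entered by a down-step of $g_i$ and left by an up-step. Steps have size at most $2$, so we obtain at least $2\lambda$ \emph{entering} edges and
at least $2\lambda$ \emph{leaving} edges. The arc strictly between any entering edge and any leaving edge fits leg $i$.
In total $g_i$ has at most $2\osc g_i\le44\lambda$ steps, and all of them lie in $\Sigma(o)$.

Sample each edge of $\Sigma(o)$ independently with probability $1/(100\lambda)$. Call leg $i$ \emph{lucky} if exactly two steps of $g_i$ are sampled,
one entering and one leaving. This has probability at least $(2/100)^2(1-44/100)>1/5000$.
Number the sampled edges $1,\dots,N$ along the boundary, starting from $o$. Each lucky leg gives a pair of numbers $a<b$, and the arc between these two edges fits it.
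Two lucky legs $i,j$ cannot give pairs with $a<a'<b'<b$, because $g_i-g_j=f_{z_i}-f_{z_j}$ would then have four alternating steps.
So distinct pairs have distinct sums $a+b$, and at most $2N$ arcs fit all lucky legs.

Repeat the experiment $\Oh(\log p)$ times independently. With probability more than $1/2$, each of the at most $p^4$ legs is lucky at least once.
With probability at least $1/2$, the total number of sampled edges is at most twice its expectation. Some outcome satisfies both conditions.
\cqed\end{proof}

\begin{claim}\label{cl:onecut}
For every arc $A$ there is a connected subgraph with at most $55\lambda$ edges that contains $o$ and meets all legs fitted by $A$.
\end{claim}
\begin{proof}
Consider only the legs fitted by $A$, and assume that there is one. Take $W=\prm B-V(A)$ as the base.
Apply Lemma~\ref{lem:subtree} to all branches of $T_i$ at $u_i$ except leg $i$. This gives a mountain $C_i\subseteq T_i$ through $u_i$.
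Let $\Gamma$ be the skyline of these mountains.

We show that a common vertex $x$ of leg $i$ and a mountain $C_j$ satisfies $d(u_i,x)<10\lambda$. Suppose not.
Let $s$ be a foot of $C_j$ with $x\in T_j[u_j,s]$. By~\eqref{eq:leg},
\[
d(o,x)+d(x,s)\le\lambda+|T_j[u_j,s]|\le\lambda+d(u_j,s)+\rho\le d(o,s)+3\lambda .
\]
Also $d(z_i,x)=d(u_i,x)-10\lambda\le d(o,x)-9\lambda$. Together these give $g_i(s)\le-6\lambda$. So $s\in A$, although $s$ lies on $W$.

Leg $i$ starts in $\Omega(\Gamma)$ and ends outside it. Its last vertex $y_i$ in $\Omega(\Gamma)$ lies on $\Gamma$ and is an inner vertex of $B$,
so it lies on some $C_j$. Hence $d(o,y_i)\le11\lambda$. Let $y$ and $y'$ be the first and the last of the vertices $y_i$ along $\Gamma$.
Take a $y$--$y'$ path of length at most $22\lambda$ and break it at its visits to $\Gamma$. Each part lies in $\Omega(\Gamma)$ or in $B(\Gamma)$.
Replace every part in $\Omega(\Gamma)$ by the subpath of $\Gamma$ with the same ends.
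By Theorem~\ref{thm:range}, this gives a $y$--$y'$ walk in $B(\Gamma)$ of length at most $44\lambda$.

The vertices $y,y_i,y',s_i$ lie on the boundary of $B(\Gamma)$ in this order, and leg $i$ runs in $B(\Gamma)$ from $y_i$ to $s_i$.
So the walk meets leg $i$. Adding a shortest path from $o$ to $y$ completes the subgraph.
\cqed\end{proof}

Let $K$ be the union of $\prm B$ and the subgraphs of Claim~\ref{cl:onecut}, over all pegs and all arcs from Claim~\ref{cl:arcs}.
By~\eqref{eq:zone}, $|K|=\Oh(p\log^2p)$. Leg $i$ meets $K$ within distance $55\lambda$ of $o$, and thus within distance $56\lambda$ of $u_i$.
As the leg is a shortest path, the lemma follows.
\end{proof}

\subsection{Cutting the cores}

\begin{lemma}\label{lem:cores}
Let $B$ be a brick of perimeter $p=\Oh(\rho)$. There is a connected subgraph $K\supseteq\prm B$ with $|K|=\Oh(p)$ that meets the core of every marked tree
that has at most $t$ leaves and more than $\rho/2$ edges in its core.
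\end{lemma}
\begin{proof}
Let $\eta=\rho/(2t(t+1))$. Partition the boundary vertices into $\Oh(1)$ arcs of length less than $\eta$.

Let $T_i$ be a marked tree as in the statement, rooted at its mark. Its core is the union of fewer than $t$ paths, each leading from a branch vertex
up to the next branch vertex or to the mark. One of these paths, $Z_i$, has length at least $\rho/(2t)=(t+1)\eta$. Let $w_i$ be its lower end.
Deleting the edges and internal vertices of $Z_i$ leaves the subtree $Y_i$ rooted at $w_i$ and another tree $Y'_i$.
Choose a leaf $s_i$ of $T_i$ in $Y'_i$. By optimality, $Y_i$ and $Y'_i$ are at distance at least $|Z_i|$, so the arc containing $s_i$ has no leaf of $Y_i$.

The \emph{type} of $T_i$ consists of the arc $A$ containing $s_i$, the set $\mathcal A$ of arcs containing leaves of $Y_i$, and the number $\lfloor|Y_i|/\eta\rfloor$.
There are $\Oh(1)$ types. Fix one, and take $W=\prm B-V(A)$ as the base.
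For each tree of this type, Lemma~\ref{lem:subtree} gives a mountain in $Y_i$ through $w_i$. The skyline $\Gamma$ of these mountains has length at most $2p$.
It suffices to show that $\Gamma$ meets $Z_i$, as we can then let $K$ consist of $\prm B$ and one skyline for each type.

The path $T_i[w_i,s_i]$ starts in $\Omega(\Gamma)$, ends outside it, and misses $W$. So it meets $\Gamma$ in a vertex $x\in Y_j$, for some $T_j$ of the same type.
If $x\notin Z_i$, then $x\in Y'_i$. In that case the union of $Y'_i$, $Y_j$, and the arcs in $\mathcal A$ is connected and contains all leaves of $T_i$.
Its number of edges is less than $|Y'_i|+|Y_i|+\eta+t\eta\le|T_i|$, a contradiction.
\end{proof}

\subsection{Counting the marks}

\begin{proof}[Proof of Theorem~\ref{thm:marks}]
We use induction on $t$. For $t=2$, apply Lemmas~\ref{lem:count} and~\ref{lem:paths}.
Let $t\ge3$, and choose one marked tree with at most $t$ leaves for each mark. Paths account for $\Oh(p^2)$ marks.
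So do the other trees whose core is a single vertex: their marks have distinct patterns, by Lemma~\ref{lem:star} with $\rho=0$.

Each remaining tree has a core with more than $\rho/2$ and at most $\rho$ edges, for some power of two $\rho\le2p$.
There are $\Oh(\log p)$ values of $\rho$. Fix one, consider only the corresponding trees, and put $L=p^2/\rho\ge p/2$.
We transform the brick in five steps. At every cut we discard the trees whose mark lands on a new boundary, and we replace each other tree by the piece
containing its mark, as in Lemma~\ref{lem:cut}(b). The number of trees discarded in this way in one step is at most the total perimeter after the cuts.

\emph{Step 1: reaching the cores.} Choose one branch vertex in each tree. Let $N_j$ be a maximal set of chosen vertices at pairwise $\pi$-distance more than
$2^j\rho$, for $0\le j\le J$, where $J\ge0$ is least with $2^J\rho\ge p$. Then $|N_J|=1$, and $|N_j|=\Oh(p^2/(4^j\rho^2))$ by Lemma~\ref{lem:packing}.
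By Lemma~\ref{lem:star}, each vertex of $N_j$ with $j<J$ can be joined to $N_{j+1}$ by a path of length $\Oh(2^j\rho)$.
The vertex of $N_J$ is joined to the boundary by a path of length less than $p$ in its tree.
These paths and the boundary form a connected subgraph with $\Oh(L)$ edges. By Lemma~\ref{lem:star} again, every chosen vertex is within distance $9\rho$ of $N_0$,
so every mark is within distance $10\rho$ of it. Cut the brick open along this subgraph.

\emph{Step 2: tightening.} Divide the brick into $44\lambda$-tight bricks by Lemma~\ref{lem:tight}, where $\lambda=12\rho$.
The total perimeter is $\Oh(L)$, and all our trees are shallow. If a tree has become a path, then its core has been cut, so it has an end within distance $\rho$ of its mark.
By Lemma~\ref{lem:shallowpaths} there are $\Oh(L\rho\log p)$ such trees, and we discard them.

\emph{Step 3: cutting the legs.} Cut each brick open along the subgraph of Lemma~\ref{lem:legs}.
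The total perimeter becomes $\Oh(L\log^2p)$, and each tree now has at most $R=\rho+56\lambda t=\Oh(\rho)$ edges.

\emph{Step 4: localizing.} Apply Lemma~\ref{lem:tight} and then Lemma~\ref{lem:local}, both with this $R$.
Each tree is now a marked tree of a brick of perimeter $\Oh(\rho)$, and the total perimeter is $\Oh(L\log^2p)$.

\emph{Step 5: cutting the cores.} Cut each brick open along the subgraph of Lemma~\ref{lem:cores}. Perimeters grow by a constant factor.

The core of every surviving tree has been cut, either in Step~5 or earlier. So these trees have at most $t-1$ leaves.
The squares of the final perimeters sum to $\Oh(\rho L\log^2p)=\Oh(p^2\log^2p)$. By induction, $\Oh(p^2\log^{3(t-3)+2}p)$ trees survive.
We discarded $\Oh(p^2\log^2p)$ trees. Summing over $\rho$ proves the theorem.
\end{proof}

\section{A near-quadratic sparsifier: proof of Theorem~\ref{thm:main}}\label{sec:finish}

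A \emph{$t$-sparsifier} of a brick $B$ is a subgraph that contains $\prm B$ and an optimal tree for every set of at most $t$ boundary vertices.

\begin{lemma}\label{lem:greedy}
For fixed $t\ge2$, a $t$-sparsifier with $\Oh(p^2\log^{3t}p)$ edges of a brick of perimeter $p$ can be found in polynomial time.
\end{lemma}
\begin{proof}
Delete inner vertices one at a time, as long as some deletion leaves a $t$-sparsifier.
Each test takes polynomial time, by running the Dreyfus--Wagner algorithm~\cite{DW} on all sets of at most $t$ boundary vertices.
In the final graph $H$, every inner vertex $v$ lies on all optimal trees for some such set. In particular, $H$ is connected, and so it is a brick.
Split one of these trees at the boundary vertices. The piece containing $v$ is a marked tree of $H$ with mark $v$ and at most $t$ leaves.
Theorem~\ref{thm:marks} therefore bounds the number of vertices of $H$, and planarity bounds its number of edges.
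\end{proof}

Let $c=3t_0$, with $t_0$ from Theorem~\ref{thm:decomp}. Given a brick $B$ of perimeter $k$, the algorithm uses the first case that applies.

\begin{description}
\item[Case 1: $k<10^6$.] Return the $t_0$-sparsifier of Lemma~\ref{lem:greedy}. It is a sparsifier, since $k\le t_0$.

\item[Case 2: a short chord exists.] Suppose that a chord of length $\ell$ splits $\prm B$ into arcs of lengths $a\le b$ with $\ell\le a/3$.
Divide $B$ along it into $B_1$ and $B_2$, find sparsifiers $H_1$ and $H_2$ recursively, and return $H=H_1\cup H_2$. Note that
\[
|\prm B_1|^2+|\prm B_2|^2=a^2+b^2+2\ell(a+b)+2\ell^2\le a^2+b^2+\tfrac{14}{9}ab<k^2 .
\]

\item[Case 3: otherwise.] A shortest path between boundary vertices consists of chords and boundary edges, so $B$ satisfies the assumption of Theorem~\ref{thm:decomp}.
Compute $K$ and $B_1,\dots,B_h$, and find a sparsifier $H_i$ of each $B_i$ recursively. Cut $B$ open along $K$, apply Lemma~\ref{lem:greedy} with $t=t_0$
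to the resulting brick of perimeter $\Oh(k)$, and let $H_0$ be the image of the output in $B$. Return $H=K\cup H_0\cup H_1\cup\dots\cup H_h$.
\end{description}

\noindent\textbf{Correctness.}
Clearly $\prm B\subseteq H$. Let $S\subseteq V(\prm B)$. In Cases~2 and~3, $S$ has an optimal tree contained in $H\cup\bigcup_iB_i$.
In Case~2 this is trivial. In Case~3, take the tree of Theorem~\ref{thm:decomp}, and use Lemma~\ref{lem:cut}(a) to move every piece with at most $t_0$ leaves into $K\cup H_0$.

Now process the subbricks $B_i$ in turn. Split the current tree at $V(\prm B_i)$. The pieces inside $B_i$ have all their leaves on $\prm B_i$,
and we replace them by optimal trees contained in $H_i$. The tree remains optimal, all its edges in $B_i$ now belong to $H$, and only edges of $H$ were added.
At the end, the tree is contained in $H$.

\medskip\noindent\textbf{Size.}
Let $\alpha$ be a constant such that the output of Case~1, and the graph $K\cup H_0$ in Case~3, have at most $\alpha k^2\log^ck$ edges.
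We show by induction on $k$ that $|H|\le2\alpha k^2\log^ck$. In Case~2 this follows from $\sum_i|\prm B_i|^2<k^2$. In Case~3,
\[
|H|\le\alpha k^2\log^ck+2\alpha\log^ck\sum_i|\prm B_i|^2\le2\alpha k^2\log^ck .
\]

\noindent\textbf{Running time.}
Every recursive step has $\sum_i|\prm B_i|^2\le k^2-1$, so there are at most $k^2$ calls. Each call receives a subgraph of the input and takes polynomial time.
Thus the algorithm runs in polynomial time. To get the stated bound, first apply~\cite[Theorem~1.1]{PPSL} and keep the component containing $\prm B$.
This takes $\Oh(k^{142}|V(B)|)$ time and leaves a brick of size $k^{\Oh(1)}$, any sparsifier of which is a sparsifier of $B$.
This concludes the proof of Theorem~\ref{thm:main}.

\section{Applications}\label{sec:apps}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
Divide $B$ by Lemma~\ref{lem:tight}, and apply Lemma~\ref{lem:local} to each $R$-tight brick. This gives bricks of perimeter at most $100R$ and total perimeter $\Oh(p)$.
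Apply Theorem~\ref{thm:main} to each of them. Return the edges of $B$ that lie in these sparsifiers or on the boundaries of the $R$-tight bricks.
There are $\Oh(pR\log^cR)$ such edges. An optimal tree with at most $R$ edges splits into full trees of the $R$-tight bricks.
By Lemmas~\ref{lem:local} and~\ref{lem:cut}(a), each of these can be replaced by a tree in the output.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apps}]
We follow the reductions of~\cite[Sections~11 and~12]{PPSL}. Each problem has a polynomial-time $2$-approximation
(see~\cite{AKR} for \textsc{Steiner Forest} and~\cite[Section~11]{PPSL} for the others). So we may assume that $k\ge1$ and that we know an integer $R\ge2$ with $k\le R\le2k$.

For (a) and (b), let $A$ be a tree with at least two edges in a connected plane graph. Slitting the plane along $A$ gives a brick of perimeter $2|A|$.
Apply Corollary~\ref{cor:small} to it, and let $F(A)$ be the image of the output. If $A$ is a single edge, let $F(A)=A$.
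Then $|F(A)|=\Ot(|A|k)$. Any tree with at most $R$ edges and all leaves in $A$ splits at $V(A)$ into pieces, and each piece can be replaced by a connected subgraph of $F(A)$
that contains its leaves and is no larger.

For (a), return $F(A)$ for a $2$-approximate Steiner tree $A$.

For (b), discard the pairs that consist of one vertex twice. At most $2k$ terminals remain. Partition them into classes by the transitive closure of being at distance at most $R$.
A class of $j$ terminals lies in a tree $A$ with at most $jR$ edges, built from shortest paths. Each component of an optimal forest has all its terminals in one class.
So the union of the sets $F(A)$ contains an optimal forest. It has $\Ot(k^3)$ edges.

For (c), Section~11.2 of~\cite{PPSL} reduces the instance in polynomial time to independent parts whose optima sum to at most $k$, plus at most $k$ forced edges.
For a part with optimum $k'$, it cuts the dual graph open into a brick of perimeter $\Oh(k'^4)$, and shows that the image of a sparsifier of this brick contains an optimal cut.
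Besides the presence of the boundary cycle, that proof uses only one property of the sparsifier: a connected subset of an optimal cut can be replaced by a tree that is no larger and contains the same boundary vertices.
Such a subset has at most $k'$ edges. So Corollary~\ref{cor:small}, with a size bound between $k'$ and $2k'$, can be used instead. It gives $\Ot(k'^5)$ edges for this part, and $\Ot(k^5)$ in total.

For (d), we use the result of Borradaile, Demaine, and Tazari~\cite{BDT} in the form of~\cite[Theorem~12.1]{PPSL}.
It finds in linear time subgraphs $A\subseteq G'\subseteq G$ such that $A$ contains the terminals, $G'$ contains everything within distance $2k$ of them,
and cutting $G'$ along $A$ gives a brick of perimeter at most $16(g+1)k$. Every optimal tree lies in $G'$, and its pieces after splitting at $V(A)$ lift to this brick.
Hence the image of the subgraph given by Corollary~\ref{cor:small} contains an optimal tree. It has $\Ot((g+1)k^2)$ edges.
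\end{proof}

\end{document}
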